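\documentclass{amsart}
\usepackage[left=33mm, right=33mm, top=25mm, bottom=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true, allcolors=red, linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\scrD}{\mathscr{D}}
\newcommand{\scrH}{\mathscr{H}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\TS}{TS}
\DeclareMathOperator{\BP}{BP}

\title[TSP for Lipschitz images]{The Analyst's Travelling Salesman Problem for Lipschitz images of the $d$-cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

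\begin{document}

\begin{abstract}
We give a necessary and sufficient condition for a metric space $E$ to be a Lipschitz image of a subset of $[0,1]^d$, for every $d$. Up to a factor depending only on $d$, the least Lipschitz constant equals
\[ \sup_{n}\ \sup_{\phi\colon\{1,\dots,n\}^d\to E}\ \min_{\pi}\ \frac{1}{n^{d-1}}\sum_{|a-b|=1}\dist\big(\phi(\pi a),\phi(\pi b)\big), \]
where $\pi$ permutes the grid. The main step shows that if each probability measure on a bounded set $E$ has a big piece on a Lipschitz image, with uniform constants, then a single Lipschitz image contains $E$. It follows that a Borel set is covered by countably many Lipschitz images of $\R^d$ if and only if it carries no purely $d$-unrectifiable measure. For doubling snowflakes we evaluate the criterion as a sum over cubes. Finally, we show that for $d\geq 2$ no criterion built from the local shape of a set, in the manner of Jones' $\beta$-numbers, can characterise subsets of Lipschitz images.
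\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X,\rho)$ be a metric space and $d\geq 1$ an integer. For $E\subseteq X$, define
\[ \Lambda_d(E)=\inf\{L : \text{there is an $L$-Lipschitz map from a subset of $[0,1]^d$ onto $E$}\}. \]
If $X$ is a Hilbert space $H$, then by Kirszbraun's theorem $\Lambda_d(E)$ is the least Lipschitz constant of a map $f\colon[0,1]^d\to H$ whose image contains $E$. The Analyst's Travelling Salesman Problem asks when $\Lambda_d(E)$ is finite and how large it is.

For $d=1$ the answer involves the numbers $\beta^d_{E,\infty}(B)=\inf_P\sup_{x\in E\cap B}\dist(x,P)/\diam B$, where $P$ runs over $d$-planes. The following is due to Jones \cite{Jon} in the plane and to Okikiolu \cite{Oki} in $\R^n$. Schul \cite{Sch} proved a version in Hilbert space.

\begin{thm}\label{t:Jones}
For $E\subseteq\R^n$ we have
\[ \Lambda_1(E)\sim_n\diam E+\sum_{Q\text{ dyadic}}\beta^1_{E,\infty}(3Q)^2\ell(Q). \]
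\end{thm}

Much of this theory has been carried over to $d\geq 2$, beginning with the uniformly rectifiable sets of David and Semmes \cite{DS1,DS2}. Recall that $E$ is \emph{lower content $d$-regular} if $\scrH^d_\infty(E\cap B(x,r))\geq cr^d$ for $x\in E$ and $0<r<\diam E$. For such sets, Azzam and Schul \cite{AS} in $\R^n$ and Hyde \cite{Hyd1} in Hilbert space compare a sum of $\beta$-numbers with $\scrH^d(E)$ plus an error term. Villa \cite{Vil} and Hyde \cite{Hyd2} place a set with finite $\beta$-sum inside a topologically stable surface of finite measure. These results control the measure of a surface but give no Lipschitz map. Characterising the subsets of Lipschitz images of a cube has remained an open problem; see \cite{Bad,BS2} and \cite[Question 1.1]{BK}.

To state our criterion we need a $d$-dimensional substitute for a tour. Write $[n]=\{1,\dots,n\}$, and write $a\sim b$ if $a,b\in[n]^d$ and $|a-b|=1$.

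\begin{defn}\label{d:TS}
An \emph{array} in $E$ is a map $\phi\colon[n]^d\to E$, not necessarily injective. Its \emph{cost} is
\[ \cost(\phi)=\frac{1}{n^{d-1}}\sum_{a\sim b}\rho(\phi(a),\phi(b)), \]
the sum being over unordered pairs. A \emph{rearrangement} of $\phi$ is an array $\phi\circ\pi$, with $\pi$ a permutation of $[n]^d$. We set
\[ \TS_d(E)=\sup_\phi\min_\pi\cost(\phi\circ\pi), \]
where the supremum is over arrays in $E$ of all sizes.
\end{defn}

For $d=1$ the minimum is the length of the shortest path through a finite list of points, so it is the classical travelling salesman problem. Our second quantity is modelled on the big pieces condition of David and Semmes, with Hausdorff measure replaced by an arbitrary measure.

\begin{defn}\label{d:BP}
For $0<\theta\leq 1$, let $\BP_{d,\theta}(E)$ be the infimum of the numbers $L$ with the following property. For every finitely supported probability measure $\mu$ on $E$ there is $A\subseteq E$ with $\Lambda_d(A)\leq L$ and $\mu(A)\geq\theta$.
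\end{defn}

Our main result is the following. It assumes no regularity, doubling or linear structure.

\begin{thm}\label{t:main}
Let $E$ be a non-empty metric space, $d\geq 1$ and $0<\theta\leq 1$. Then
\begin{equation}\label{e:main1}
\Lambda_d(E)\sim_d\TS_d(E)
\end{equation}
and
\begin{equation}\label{e:main2}
\BP_{d,\theta}(E)\leq\Lambda_d(E)\lesssim_d\theta^{-1/d}\big(\diam E+\BP_{d,\theta}(E)\big).
\end{equation}
\end{thm}

\begin{rem}
For $d=1$, \eqref{e:main1} is parametrisation by arc length. For $d\geq 2$, a bound on the cost gives a Lipschitz bound only after some entries of the array have been discarded. The difficulty is to recover the discarded points. Applying the hypothesis again to what is left loses a factor that grows with the number of points, and \eqref{e:main2} says that this loss can be avoided. The power of $\theta$ is sharp, as one sees from $N$ equidistant points and $\theta=1/N$.
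\end{rem}

From now on, a \emph{Lipschitz image} is the image of a subset of $\R^d$ under a Lipschitz map. A finite Borel measure is \emph{$d$-rectifiable} if it is carried by countably many Lipschitz images, and \emph{purely $d$-unrectifiable} if it vanishes on each of them. We do not ask for absolute continuity with respect to $\scrH^d$. Theorem \ref{t:main} gives an analogue of Frostman's lemma for rectifiability.

\begin{thm}\label{t:Frostman}
Let $E$ be a Suslin subset, for instance a Borel subset, of a complete separable metric space. Then exactly one of the following holds.
\begin{enumerate}
\item $E$ is covered by countably many Lipschitz images.
\item Some compact subset of $E$ carries a purely $d$-unrectifiable probability measure.
\end{enumerate}
\end{thm}

For a large class of spaces the criterion can be evaluated. A \emph{system of cubes} on a bounded space $X$ is a sequence $\scrD_0=\{X\},\scrD_1,\scrD_2,\dots$ of countable Borel partitions, each refining the one before, with
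\[ \diam Q\leq\ell(Q):=\ell_k:=\lambda^k\ell_0\qquad\text{for } Q\in\scrD_k. \]
Here $\ell_0>0$ and $0<\lambda<1$. We write $\scrD$ for the disjoint union of the $\scrD_k$. The system has \emph{overlap $N$} if each set of diameter at most $\ell_k$ meets at most $N$ cubes of $\scrD_k$. The Christ--David cubes of a doubling space are an example \cite{HK}. With the convention $0^0=0$, put
\[ \Gamma_d(X)=\sup_\mu\sum_{Q\in\scrD}\ell(Q)\,\mu(Q)^{1-1/d}, \]
where $\mu$ runs over Borel probability measures. We call $X$ a \emph{snowflake} if there are $p>1$ and $M\geq 1$ such that
\begin{equation}\label{e:snow}
\rho(x_1,x_m)^p\leq M\sum_{i<m}\rho(x_i,x_{i+1})^p\qquad\text{for all } x_1,\dots,x_m\in X.
\end{equation}
Uniformly disconnected spaces and the von Koch curve are snowflakes; see \cite{TW} for other descriptions of this class.

\begin{thm}\label{t:cubes}
Let $X$ be a bounded metric space with a system of cubes, and let $\mu$ be a finite Borel measure on $X$.
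\begin{enumerate}
\item We have $\Lambda_d(X)\lesssim_{d,\lambda}\Gamma_d(X)$. Moreover, $\mu$ is $d$-rectifiable provided
\begin{equation}\label{e:pointwise}
\sum_{Q\in\scrD,\ Q\ni x}\frac{\ell(Q)}{\mu(Q)^{1/d}}<\infty\qquad\text{for $\mu$-a.e. } x.
\end{equation}
\item Suppose $X$ is a snowflake and the system has overlap $N$. Then
\[ \ell_0+\Lambda_d(X)\sim_{d,\lambda,p,M,N}\Gamma_d(X), \]
and $\mu$ is $d$-rectifiable if and only if \eqref{e:pointwise} holds.
\end{enumerate}
\end{thm}

We do not obtain such a formula for arbitrary sets, and our last result shows that there is none of Jones' type. Let $\Delta$ be the collection of half-open dyadic subcubes of $[0,1)^{d+1}$. For $Q\in\Delta$, let $\ell(Q)$ be its side-length and $B_Q$ the concentric ball of radius $\diam Q$. For a ball $B$ of radius $r$, put
\[ d_B(E,F)=\frac1r\max\Big\{\sup_{x\in E\cap B}\dist(x,F),\ \sup_{x\in F\cap B}\dist(x,E)\Big\}. \]

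\begin{thm}\label{t:nolocal}
Let $d\geq 2$, $C_0\geq 1$, and let $\omega\colon(0,1]\to(0,1]$ be non-decreasing. There are compact, lower content $d$-regular sets $E,F\subseteq[0,1)^{d+1}$ of finite $\scrH^d$-measure, and a bijection $\sigma\colon\Delta\to\Delta$ preserving side-lengths and inclusions, with the following properties.
\begin{enumerate}
\item A cube $Q\in\Delta$ meets $E$ if and only if $\sigma(Q)$ meets $F$. In that case there is an isometry $T$ of $\R^{d+1}$ with $T(Q)=\sigma(Q)$ and
\[ d_{C_0B_Q}(E,T^{-1}(F))\leq\omega(\ell(Q)). \]
\item $E$ is contained in the image of a Lipschitz map $[0,1]^d\to\R^{d+1}$.
\item $F$ cannot be covered by countably many Lipschitz images.
\end{enumerate}
\end{thm}

\begin{rem}
The function $\omega$ may tend to zero as fast as we like. So $E$ and $F$ have the same tree of cubes, and their shapes near corresponding cubes agree to any prescribed accuracy. In particular, for every $k$ and every $Q$ meeting $E$,
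\[ \beta^k_{F,\infty}(\tfrac12C_0B_{\sigma(Q)})\lesssim\beta^k_{E,\infty}(C_0B_Q)+\omega(\ell(Q)) \]
whenever $\omega(\ell(Q))\leq 1/2$, and likewise with the two sets interchanged. The sets differ only in the relative orientation of features at widely separated scales. Theorem \ref{t:Jones} shows that this cannot happen when $d=1$.
\end{rem}

The closest earlier results on $\Lambda_d$ for $d\geq 2$ are sufficient conditions. Balka and Keleti \cite{BK} show that upper box dimension less than $d$ is enough. Badger and Schul \cite{BS2} use packings of cubes to reach a condition of the form $\sum_k\ell_k(\#\scrD_k)^{1/d}<\infty$. By H\"older's inequality this sum dominates $\Gamma_d$. In the nearly flat case, David and Toro \cite{DT} construct bi-Lipschitz parametrisations, and \cite{Hyd1} extends their construction to Hilbert space. Big pieces of Lipschitz images in Ahlfors regular metric spaces are characterised in \cite{BHS}. The $1$-rectifiable measures in $\R^n$ were identified in \cite{BS1}, and \cite{Bad} poses the corresponding problem for $d\geq 2$.

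Several ideas in the proofs come from elsewhere. We use Brenier's monotone transport \cite{Bre} and Minty's observation \cite{Min} that the identity plus a monotone map increases distances. Lipschitz maps that enlarge a given small set appear in \cite{ACP}. Repeated sampling from a fractional cover is familiar from algorithms for Steiner trees \cite{BGRS}. The quantity $\Gamma_d$ is a relative of the majorising measure functionals of Fernique and Talagrand \cite{Tal}.

\subsection{Structure of the paper}
Section \ref{s:prelim} contains two elementary lemmas. We prove \eqref{e:main2} in Section \ref{s:BP}. Its key step, Lemma \ref{l:attach}, inserts many small pieces into an existing parametrisation while hardly changing the Lipschitz constant. We deduce \eqref{e:main1} in Section \ref{s:arrays}. Theorems \ref{t:Frostman}, \ref{t:cubes} and \ref{t:nolocal} are proved in Sections \ref{s:Frostman}, \ref{s:cubes} and \ref{s:nolocal}.

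\section{Preliminaries}\label{s:prelim}

We write $a\lesssim b$ if $a\leq Cb$, and $a\sim b$ for numbers with $a\lesssim b\lesssim a$. Constants depend only on $d$ unless we say otherwise. Closed and open balls are denoted $B(x,r)$ and $U(x,r)$. We write $|A|$ for Lebesgue measure and $\#A$ for cardinality. The \emph{distribution} of an array $\phi\colon[n]^d\to E$ is $\mu_\phi=n^{-d}\sum_a\delta_{\phi(a)}$. It is unchanged by rearrangement. For all large $n$, a given finitely supported probability measure can be approximated by such distributions as closely as we wish.

\subsection{Expanding maps}
A map $g\colon E\to\R^d$ is \emph{expanding} if $|g(x)-g(x')|\geq\rho(x,x')$ for all $x,x'\in E$.

\begin{lem}\label{l:basic}
Let $E\subseteq X$ and $0\leq L<\infty$.
\begin{enumerate}
\item $\Lambda_d(E)\leq L$ if and only if there is an expanding map $g\colon E\to[0,L]^d$.
\item $\Lambda_d(E)=\Lambda_d(\overline E)=\sup\{\Lambda_d(Y):Y\subseteq E\text{ finite}\}$.
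\item If $E$ is a union of $k$ sets with $\Lambda_d\leq L$, then $\Lambda_d(E)\leq 2k^{1/d}(L+\diam E)$.
\end{enumerate}
\end{lem}

\begin{proof}
An expanding map into $[0,L]^d$ has a $1$-Lipschitz inverse. Conversely, a right inverse of an $L$-Lipschitz surjection becomes expanding when multiplied by $L$. Now suppose that every finite $Y\subseteq E$ has $\Lambda_d(Y)\leq L$. The sets
\[ \{g\in([0,L+1]^d)^E : g|_Y\text{ is expanding with values in }[0,L+\varepsilon]^d\},\qquad 0<\varepsilon<1, \]
are closed and have the finite intersection property. By Tychonoff's theorem they have a common element. This gives (1) and the formula in (2). A finite subset of $\overline E$ is a limit of finite subsets of $E$, so $\Lambda_d(\overline E)=\Lambda_d(E)$. For (3), place $k$ cubes of side $L$, at mutual distance at least $\diam E$, in a cube of side $\lceil k^{1/d}\rceil(L+\diam E)$.
\end{proof}

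\subsection{Monotone partitions}
The following is the semi-discrete case of Brenier's theorem \cite{Bre,AHA}. We include the short proof.

\begin{lem}\label{l:monotone}
Let $s_1,\dots,s_N\in\R^d$ and $m_1,\dots,m_N>0$, and let $\Omega$ be a ball with $|\Omega|=\sum_jm_j$. There are disjoint Borel sets $\Omega_j\subseteq\Omega$ with $|\Omega_j|=m_j$ such that
\begin{equation}\label{e:monotone}
|(s_j+v)-(s_k+v')|^2\geq|s_j-s_k|^2+|v-v'|^2\qquad\text{for } v\in\Omega_j,\ v'\in\Omega_k.
\end{equation}
In particular, the sets $s_j+\Omega_j$ are disjoint.
\end{lem}

\begin{proof}
By merging equal points, and subdividing their set afterwards, we may assume the $s_j$ are distinct. For $c\in\R^N$ let
\[ \Psi(c)=\int_\Omega\max_j\big(\langle v,s_j\rangle-c_j\big)\,dv+\sum_jm_jc_j. \]
Adding the same number to each $c_j$ does not change $\Psi$. When $\min_jc_j=0$, the integral is bounded below independently of $c$. Hence $\Psi$ has a minimiser $c$. For almost every $v$ the maximum is attained by a unique index. Let $\Omega_j$ be the set where this index is $j$. Then $0=\partial_j\Psi(c)=m_j-|\Omega_j|$. For $v\in\Omega_j$ and $v'\in\Omega_k$ we have $\langle v,s_j-s_k\rangle\geq c_j-c_k\geq\langle v',s_j-s_k\rangle$, and \eqref{e:monotone} follows by expanding the square.
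\end{proof}

\section{Covering a set from its big pieces}\label{s:BP}

In this section we prove \eqref{e:main2}. The first inequality is clear. The second will follow from the next proposition.

\begin{prop}\label{p:random}
Let $E$ be a finite metric space with $\diam E\leq 1$. Suppose there is a random subset $A\subseteq E$ which always satisfies $\Lambda_d(A)\leq 1$, and such that $\mathbb P(x\in A)\geq 1/2$ for each $x\in E$. Then $\Lambda_d(E)\lesssim 1$.
\end{prop}

We first deduce \eqref{e:main2} from it.

\begin{proof}[Proof of \eqref{e:main2}]
By Lemma \ref{l:basic}(2) we may assume $E$ is finite. Let $L>\BP_{d,\theta}(E)$. Consider the finite game in which one player picks $x\in E$, the other picks $A\subseteq E$ with $\Lambda_d(A)\leq L$, and the payoff is $1_A(x)$. By the minimax theorem, there is a random such set $A$ with $\mathbb P(x\in A)\geq\theta$ for every $x$.

Let $A'$ be the union of $k=\lceil 1/\theta\rceil$ independent copies of $A$. Then $\mathbb P(x\in A')\geq 1-(1-\theta)^k\geq 1/2$. By Lemma \ref{l:basic}(3), $\Lambda_d(A')\leq L':=2k^{1/d}(L+\diam E)$. Proposition \ref{p:random}, applied to the metric $\rho/L'$, gives $\Lambda_d(E)\lesssim L'$.
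\end{proof}

To prove Proposition \ref{p:random} we add independent copies of $A$ one at a time. The new points contributed by each copy will split into pieces lying near the old points, and the total volume of these pieces will decay geometrically.

\begin{defn}\label{d:attach}
Let $Y\subseteq Y'$ be non-empty finite subsets of a metric space.
\begin{enumerate}
\item For $K\geq 1$ and $R>0$, a \emph{$(K,R)$-chart} on $Y$ is a map $g\colon Y\to B(0,R)\subseteq\R^d$ with $\rho(x,x')\leq K|g(x)-g(x')|$ for all $x,x'\in Y$.
\item We say $Y'$ is \emph{attached to $Y$ with weight $w$} if $Y'\setminus Y$ has a partition into finitely many \emph{pieces} $P_i$, $i\in I$, with the following data. There are numbers $\delta_i>0$ with $\sum_i\delta_i^d\leq w$, points $z_i\in Y$ with $P_i\subseteq B(z_i,2\delta_i)$, and expanding maps $g_i\colon P_i\to B(0,\delta_i)$.
\end{enumerate}
\end{defn}

If $Y$ has a $(K,R)$-chart, then $\Lambda_d(Y)\leq 2KR$. We keep the two constants separate because errors in $K$ will multiply, while errors in $R$ will add.

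\subsection{Inserting pieces}

\begin{lem}\label{l:attach}
Suppose $Y$ has a $(K,R)$-chart and $Y'$ is attached to $Y$ with weight $w$. Then, for each $0<\eta\leq 1$, the set $Y'$ has an $(e^{C\eta}K,\ R+C\eta^{-1}w^{1/d})$-chart.
\end{lem}

We first insert half of the weight.

\begin{lem}\label{l:half}
With the same assumptions, suppose $I\neq\emptyset$. There is $J\subseteq I$ with $\sum_{i\notin J}\delta_i^d\leq\frac12\sum_{i\in I}\delta_i^d$ such that $Y''=Y\cup\bigcup_{i\in J}P_i$ has a $((1+\eta)K,\ R+C\eta^{-1}w^{1/d})$-chart.
\end{lem}

\begin{proof}
Let $g$ be the chart on $Y$. Put $r_i=3\delta_i$ and $R_i=(1+1/\eta)r_i$. We apply Lemma \ref{l:monotone} with the disjoint union of $I$ and $Y$ as index set. For $i\in I$ take $s_i=g(z_i)$ and $m_i=|B(0,2R_i)|$. For $x\in Y$ take $s_x=g(x)$ and $m_x=(\#Y)^{-1}\sum_{i\in I}m_i$. We centre $\Omega$ at the origin. Its radius is at most $C\eta^{-1}w^{1/d}$.

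\medskip
\noindent\textbf{Claim:} There are $J\subseteq I$ as in the statement and points $y_i\in s_i+\Omega_i$, $i\in J$, such that the balls $B(y_i,R_i)$ are disjoint.

\begin{proof}[Proof of Claim]
Go through $I$ in order of decreasing $\delta_i$. Put $i$ in $J$ if there is $y_i\in s_i+\Omega_i$ such that $B(y_i,R_i)$ misses all the balls chosen so far, and fix such a point. If $i\notin J$, then
\[ s_i+\Omega_i\subseteq\bigcup_{j\in J}B(y_j,2R_j), \]
because the earlier balls have radius at least $R_i$. The sets $s_i+\Omega_i$ are disjoint and have measure $|B(0,2R_i)|$. Therefore $\sum_{i\notin J}\delta_i^d\leq\sum_{j\in J}\delta_j^d$.
\end{proof}

Next we open a hole at each $y_i$. Define $\Xi\colon\R^d\to\R^d$ to be the identity outside the balls $B(y_i,R_i)$, $i\in J$, and inside them set
\[ \Xi(y_i+te)=y_i+(1+\eta)\max\{t-r_i,0\}\,e,\qquad |e|=1,\quad 0\leq t\leq R_i. \]
Since $(1+\eta)(R_i-r_i)=R_i$, this map is continuous. It is $(1+\eta)$-Lipschitz on each ball, and hence on $\R^d$. It equals $y_i$ on $B(y_i,r_i)$, and it moves no point by more than $\max_ir_i\leq 3w^{1/d}$. Every point of $\R^d$ has a preimage outside $\bigcup_{i\in J}U(y_i,r_i)$.

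For $x\in Y$, pick a point of $s_x+\Omega_x$ and let $g'(x)$ be such a preimage of it. For $x\in P_i$ with $i\in J$, let $g'(x)=y_i+g_i(x)$. Then $g'$ maps $Y''$ into $B(0,R+C\eta^{-1}w^{1/d})$.

It remains to check the Lipschitz estimate. It holds for two points of the same piece, since $g_i$ is expanding. Let $x,x'\in Y''$ be two points which do not lie in a common piece. Put
\[ (\hat x,\varepsilon)=(x,0)\quad\text{if } x\in Y,\qquad(\hat x,\varepsilon)=(z_i,2\delta_i)\quad\text{if } x\in P_i, \]
and define $(\hat x',\varepsilon')$ from $x'$ in the same way. Then $\rho(x,\hat x)\leq\varepsilon$ and $\rho(x',\hat x')\leq\varepsilon'$. The point $\Xi(g'(x))$ lies in a set $s_j+\Omega_j$ with $s_j=g(\hat x)$, and similarly for $x'$. So \eqref{e:monotone} gives
\begin{equation}\label{e:half1}
\rho(\hat x,\hat x')\leq K|g(\hat x)-g(\hat x')|\leq K|\Xi(g'(x))-\Xi(g'(x'))|.
\end{equation}
If $x\in P_i$, then $g'(x)\in B(y_i,\delta_i)$ and $g'(x')\notin U(y_i,3\delta_i)$. Hence $\Xi$ is constant on the initial part, of length $\varepsilon$, of the segment from $g'(x)$ to $g'(x')$. In the same way it is constant on the final part of length $\varepsilon'$, and these two parts do not overlap. Thus
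\begin{equation}\label{e:half2}
|\Xi(g'(x))-\Xi(g'(x'))|\leq(1+\eta)\big(|g'(x)-g'(x')|-\varepsilon-\varepsilon'\big).
\end{equation}
Since $K\geq 1$, \eqref{e:half1} and \eqref{e:half2} give
\[ \rho(x,x')\leq\varepsilon+\varepsilon'+\rho(\hat x,\hat x')\leq(1+\eta)K|g'(x)-g'(x')|.\qedhere \]
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:attach}]
After an application of Lemma \ref{l:half}, the remaining pieces attach $Y'$ to $Y''$ with weight $w/2$. Apply the lemma repeatedly. At step $m=0,1,\dots$ the weight is $2^{-m}w$, and we use $\eta_m=2^{-m/(2d)}\eta$ in place of $\eta$. Each step inserts at least one piece, so the process ends with a chart on $Y'$. Finally,
\[ \prod_m(1+\eta_m)\leq e^{C\eta}\qquad\text{and}\qquad\sum_m\eta_m^{-1}(2^{-m}w)^{1/d}\lesssim\eta^{-1}w^{1/d}.\qedhere \]
\end{proof}

\subsection{The weight of a new sample}
Let $E$ be finite with $\diam E\leq 1$. For each non-empty $A\subseteq E$ with $\Lambda_d(A)\leq 1$, fix an expanding map $g_A\colon A\to[0,1]^d$. Fix also a Borel map $p_A\colon[-1,2]^d\to A$ such that $g_A(p_A(t))$ is a point of $g_A(A)$ nearest to $t$.

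\begin{lem}\label{l:weight}
For each such $A$ and each non-empty $Y\subseteq E$, the set $Y\cup A$ is attached to $Y$ with weight $C\,|\{t\in[-1,2]^d:p_A(t)\notin Y\}|$.
\end{lem}

\begin{proof}
Write $g=g_A$ and $p=p_A$. For $x\in A\setminus Y$, let $\delta(x)=\dist(x,Y)\in(0,1]$ and $U_x=U(g(x),\delta(x)/2)$. If $t\in U_x$, then $t\in[-1,2]^d$ and
\[ \rho(p(t),x)\leq|g(p(t))-g(x)|\leq 2|t-g(x)|<\delta(x), \]
so $p(t)\notin Y$.

Select disjoint balls $U_{x_i}$ greedily, in order of decreasing radius, and put $\delta_i=\delta(x_i)$. By the above, $\sum_i\delta_i^d\lesssim|\{p\notin Y\}|$. For each $x\in A\setminus Y$, the ball $U_x$ meets a selected ball $U_{x_i}$ which is at least as large. Then $|g(x)-g(x_i)|\leq\delta_i$. Assign $x$ to one such $i$, and let $P_i$ be the set of points assigned to $i$. Put $g_i=g-g(x_i)$, and let $z_i$ be a point of $Y$ nearest to $x_i$. For $x\in P_i$ we have $\rho(x,z_i)\leq\rho(x,x_i)+\delta_i\leq 2\delta_i$, as required.
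\end{proof}

\begin{proof}[Proof of Proposition \ref{p:random}]
We may assume $A$ is never empty. Let $A_1,A_2,\dots$ be independent copies of $A$, and let $Y_k=A_1\cup\dots\cup A_k$. By Lemma \ref{l:weight}, $Y_{k+1}$ is attached to $Y_k$ with weight
\[ w_k=C\,|\{t\in[-1,2]^d:p_{A_{k+1}}(t)\notin Y_k\}|. \]
For fixed $t$, the point $p_{A_{k+1}}(t)$ is independent of $Y_k$. Each point of $E$ is missed by $Y_k$ with probability at most $2^{-k}$. By Fubini's theorem, $\mathbb E\,w_k\lesssim 2^{-k}$.

Let $\eta_k=2^{-k/(2d)}$. By Jensen's inequality,
\[ \mathbb E\sum_{k\geq 1}\eta_k^{-1}w_k^{1/d}\lesssim\sum_{k\geq 1}2^{-k/(2d)}\lesssim 1. \]
Since $E$ is finite, almost surely $Y_k=E$ for some $k$. Fix an outcome for which this holds and $\sum_k\eta_k^{-1}w_k^{1/d}\lesssim 1$. The set $Y_1$ has a $(1,\sqrt d)$-chart. Applying Lemma \ref{l:attach} to $Y_k\subseteq Y_{k+1}$ with $\eta=\eta_k$, for $k=1,2,\dots$ in turn, we obtain a $(K,R)$-chart on $E$ with
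\[ K\leq\exp\Big(C\sum_k\eta_k\Big)\lesssim 1,\qquad R\leq\sqrt d+C\sum_k\eta_k^{-1}w_k^{1/d}\lesssim 1.\qedhere \]
\end{proof}

\section{Estimating the cost of arrays}\label{s:arrays}

In this section we prove \eqref{e:main1}. The first lemma is a discrete form of the fact that monotone maps have bounded variation \cite{AA}.

\begin{lem}\label{l:arrange}
Every array in $E$ has a rearrangement of cost at most $C\Lambda_d(E)$.
\end{lem}

\begin{proof}
We may assume $L=\Lambda_d(E)<\infty$. Let $g\colon E\to[0,L]^d$ be expanding. Among the rearrangements of the given array, let $\phi$ maximise $\sum_a\langle t_a,a\rangle$, where $t_a=g(\phi(a))$. Then the set of pairs $(a,t_a)$ is cyclically monotone. By Rockafellar's theorem \cite{Roc}, it lies in the subdifferential of a convex function $u$. Replacing $u$ by $\max_a(u(a)+\langle t_a,\cdot-a\rangle)$, we may assume $u$ is $\sqrt dL$-Lipschitz on $\R^d$.

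For $v\in\Z^d$ with $|v|\leq 2$, put
\[ D_v(a)=u(a+v)-2u(a)+u(a-v)\geq 0. \]
If $v\neq 0$, the grid $[n]^d$ splits into at most $2dn^{d-1}$ arithmetic progressions with step $v$. The sum of $D_v$ telescopes on each of them, so
\begin{equation}\label{e:telescope}
\sum_{a\in[n]^d}D_v(a)\lesssim Ln^{d-1}.
\end{equation}
Fix $a\sim b$ and let $q(y)=u(y)-u(a)-\langle t_a,y-a\rangle$. Then $q\geq 0$, and so $q(a+v)\leq q(a+v)+q(a-v)=D_v(a)$. As $t_b-t_a$ is a subgradient of $q$ at $b$, for each coordinate vector $e_i$ we have
\[ \langle t_b-t_a,\pm e_i\rangle\leq q(b\pm e_i)-q(b)\leq D_{b\pm e_i-a}(a). \]
Hence $\rho(\phi(a),\phi(b))\leq|t_a-t_b|\lesssim\sum_{|v|\leq 2}D_v(a)$. Now sum over $a\sim b$ and use \eqref{e:telescope}.
\end{proof}

The second lemma is the usual maximal function truncation; compare \cite{Haj}.

\begin{lem}\label{l:truncate}
For every array $\phi$ in $E$ there is $A\subseteq E$ with $\Lambda_d(A)\lesssim\cost(\phi)$ and $\mu_\phi(A)\geq 3/4$.
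\end{lem}

\begin{proof}
We may assume $\cost(\phi)>0$. Let $h(a)=\sum_{b\sim a}\rho(\phi(a),\phi(b))$, so that $\sum_ah(a)=2n^{d-1}\cost(\phi)$. By a cube of side $m$ we mean a translate of $[m]^d$ contained in $[n]^d$. Let $h^*(a)$ be the largest average of $h$ over a cube containing $a$.

Let $R$ be a cube of side $m$. Join each pair of its points by changing the coordinates one after another. Each edge is used by at most $m^{d+1}$ ordered pairs, and so
\begin{equation}\label{e:Poincare}
\frac{1}{m^{2d}}\sum_{y,y'\in R}\rho(\phi(y),\phi(y'))\leq\frac{m}{m^d}\sum_{y\in R}h(y).
\end{equation}
Given $a\in R$, choose cubes $R=R_0\supseteq R_1\supseteq\dots\supseteq R_J=\{a\}$ with sides $m_{j+1}=\lceil m_j/2\rceil$. By \eqref{e:Poincare}, the average of $\rho(\phi(y),\phi(y'))$ over $R_j\times R_{j+1}$ is at most $2^dm_jh^*(a)$. By the triangle inequality, the average of $\rho(\phi(a),\phi(y))$ over $y\in R$ is then at most $Cmh^*(a)$. Two distinct points $a,b$ lie in a common cube of side at most $2|a-b|$. Thus
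\[ \rho(\phi(a),\phi(b))\lesssim|a-b|\,(h^*(a)+h^*(b)). \]
By the weak type $(1,1)$ inequality, the set $G=\{h^*\leq C\cost(\phi)/n\}$ has at least $\frac34n^d$ points if $C$ is large. The map $y\mapsto\phi(ny)$ has Lipschitz constant $\lesssim\cost(\phi)$ on $n^{-1}G\subseteq[0,1]^d$. Take $A=\phi(G)$.
\end{proof}

\begin{proof}[Proof of \eqref{e:main1}]
Lemma \ref{l:arrange} gives $\TS_d(E)\lesssim\Lambda_d(E)$. Conversely, let $\mu$ be a finitely supported probability measure on $E$. Choose an array $\phi$ with $|\mu_\phi(A)-\mu(A)|\leq 1/8$ for all sets $A$, and rearrange it so that $\cost(\phi)\leq\TS_d(E)$. Lemma \ref{l:truncate} then shows that $\BP_{d,5/8}(E)\lesssim\TS_d(E)$. Testing with $\mu=\frac12(\delta_x+\delta_y)$ gives $\diam E\leq\sqrt d\,\BP_{d,5/8}(E)$. By \eqref{e:main2}, $\Lambda_d(E)\lesssim\TS_d(E)$.
\end{proof}

\section{Purely unrectifiable measures}\label{s:Frostman}

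In this section we prove Theorem \ref{t:Frostman}. The two alternatives clearly exclude each other. Assume that (1) fails. We begin with a standard localisation; compare \cite{Sol}.

Write $E=\psi(Z)$, where $Z$ is a complete separable metric space and $\psi$ is continuous. Call $V\subseteq Z$ \emph{small} if $\psi(V)$ is a countable union of sets with finite $\Lambda_d$. By separability, the union of all small open sets is small. Its complement is closed and non-empty, and none of its non-empty relatively open subsets is small. Replacing $Z$ by this complement, we may assume that $\Lambda_d(\psi(V))=\infty$ for every non-empty open $V\subseteq Z$.

By shrinking $V$ we can make $\psi(V)$ bounded. So \eqref{e:main2} shows that, for each such $V$ and each $k\geq 1$, there is a finitely supported probability measure $\nu$ on $\psi(V)$ with
\begin{equation}\label{e:spread}
\nu(A)<1/k\qquad\text{whenever }\Lambda_d(A)\leq 2k.
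\end{equation}
Property \eqref{e:spread} is preserved by convex combinations.

We construct probability measures $\mu_k$ with finite supports $Y_k$, numbers $\varepsilon_k>0$, and closed balls $W_{k,y}\subseteq Z$ for $y\in Y_k$. They will satisfy the following.
\begin{itemize}
\item Distinct points of $Y_k$ are more than $4\varepsilon_k$ apart.
\item $W_{k,y}$ has radius at most $2^{-k}$, and $\psi(W_{k,y})\subseteq B(y,\varepsilon_k)$.
\end{itemize}
Start with a Dirac mass $\mu_0$ at a point of $\psi(Z)$ and a small ball around one of its preimages. Suppose stage $k-1$ is complete. For $y\in Y_{k-1}$, let $\nu_y$ be given by \eqref{e:spread} with $V$ the interior of $W_{k-1,y}$. The measures $\nu_y$ have disjoint supports. Put
\[ \mu_k=\sum_{y\in Y_{k-1}}\mu_{k-1}(\{y\})\,\nu_y \]
and choose $\varepsilon_k$ small. For $y'$ in the support of $\nu_y$, let $W_{k,y'}\subseteq W_{k-1,y}$ be a sufficiently small ball centred at a preimage of $y'$ in $V$.

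The balls of each stage are disjoint. Since $Z$ is complete, the set $\bigcap_k\bigcup_yW_{k,y}$ is compact, and it carries a probability measure giving mass $\mu_k(\{y\})$ to each $W_{k,y}$. Let $\mu$ be the image of this measure under $\psi$. It is carried by a compact subset of $E$, and $\mu(B(y,\varepsilon_k))=\mu_k(\{y\})$ for $y\in Y_k$.

Let $A$ be closed with $\Lambda_d(A)<\infty$, and let $k\geq\max\{1,\Lambda_d(A)\}$. Let $A'$ be the set of $y\in Y_k$ for which $B(y,\varepsilon_k)$ contains a point $x_y\in A$. The map $x_y\mapsto y$ is $2$-Lipschitz, so $\Lambda_d(A')\leq 2k$. Since $\mu_k$ satisfies \eqref{e:spread},
\[ \mu(A)\leq\mu_k(A')<1/k. \]
Thus $\mu(A)=0$. By Lemma \ref{l:basic}(2), every Lipschitz image is covered by countably many such sets $A$. This proves Theorem \ref{t:Frostman}. \qed

\section{Estimating by sums over cubes}\label{s:cubes}

In this section we prove Theorem \ref{t:cubes}.

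\subsection{The upper bound}

\begin{proof}[Proof of Theorem \ref{t:cubes}(1)]
Constants in this proof may depend on $\lambda$. Let $n$ be a power of $2$, and order $[n]^d$ so that each of its dyadic subcubes is an interval. An interval $I$ in this order has at most $C(\#I)^{1-1/d}$ boundary edges. This is clear if $d=1$. If $d\geq 2$, then $I$ is a union of dyadic cubes of side at most $(\#I)^{1/d}$, with at most $2^{d+1}$ cubes of each size. Their numbers of boundary edges are bounded by a geometric series.

Let $\phi\colon[n]^d\to X$ be an array. Since the partitions are nested, we can rearrange $\phi$ so that $\phi^{-1}(Q)$ is an interval for every $Q\in\scrD$. If $\phi(a)$ and $\phi(b)$ are first separated by $\scrD_k$, then their distance is at most $\ell_{k-1}$. Therefore
\[ \cost(\phi)\lesssim\frac{1}{n^{d-1}}\sum_{Q\in\scrD}\ell(Q)\big(\#\phi^{-1}(Q)\big)^{1-1/d}=\sum_{Q\in\scrD}\ell(Q)\mu_\phi(Q)^{1-1/d}\leq\Gamma_d(X). \]
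As in the proof of \eqref{e:main1}, Lemma \ref{l:truncate} now gives $\BP_{d,5/8}(X)\lesssim\Gamma_d(X)$. Since $\diam X\leq\ell_0\leq\Gamma_d(X)$, \eqref{e:main2} yields $\Lambda_d(X)\lesssim\Gamma_d(X)$.

For the statement about $\mu$, let $A_m$ be the set where the sum in \eqref{e:pointwise} is at most $m$. Let $\nu$ be a probability measure on $A_m$. Considering separately the cases $\nu(Q)\geq\mu(Q)$ and $\nu(Q)<\mu(Q)$, we get
\[ \sum_{Q\cap A_m\neq\emptyset}\ell(Q)\nu(Q)^{1-1/d}\leq\int\sum_{Q\ni x,\ Q\cap A_m\neq\emptyset}\frac{\ell(Q)}{\mu(Q)^{1/d}}\,d(\nu+\mu)(x)\leq m(1+\mu(X)). \]
In the last step we used that any finite set of the cubes in the inner sum has a common point in $A_m$. Applying the first part to $A_m$, with the restricted system of cubes, gives $\Lambda_d(A_m)<\infty$. If \eqref{e:pointwise} holds, the sets $A_m$ carry $\mu$.
\end{proof}

\subsection{The lower bound}
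The next two lemmas will also be used in Section \ref{s:nolocal}. The first turns an estimate along paths into a lower bound for $\Lambda_d$.

\begin{lem}\label{l:LW}
Let $(S_j)$ be a countable family of Borel subsets of $X$, and let $y_j\geq 0$ and $D\geq 0$. Suppose that every finite sequence $x_1,\dots,x_m$ in $X$ satisfies
\begin{equation}\label{e:paths}
\sum\{y_j:S_j\text{ contains some }x_i\}\leq D+\sum_{i<m}\rho(x_i,x_{i+1}).
\end{equation}
Then, for every Borel probability measure $\mu$ on $X$ and every Borel set $A\subseteq X$,
\[ \sum_jy_j\,\mu(A\cap S_j)^{1-1/d}\leq D+C\Lambda_d(A). \]
\end{lem}

\begin{proof}
We may assume that the family is finite and that $\mu(A)>0$. Replacing $\mu$ by $\mu|_A/\mu(A)$ only increases the left-hand side. The sets $S_j$ cut $A$ into finitely many cells, and we may move the mass of each cell to one of its points. By approximation, it is then enough to treat $\mu=\mu_\phi$ for an array $\phi$ in $A$. By Lemma \ref{l:arrange} we may assume $\cost(\phi)\lesssim\Lambda_d(A)$.

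The Loomis--Whitney inequality \cite{LW} says that a finite set $G\subseteq\Z^d$ satisfies $(\#G)^{d-1}\leq\prod_{i=1}^dN_i$, where $N_i$ is the number of lines parallel to $e_i$ which meet $G$. Hence $(\#G)^{1-1/d}\leq\frac1d\sum_iN_i$. Apply this to $G=\phi^{-1}(S_j)$, multiply by $y_j$ and sum over $j$. Then use \eqref{e:paths} on each of the $dn^{d-1}$ lines of the grid. Every edge lies on exactly one line, so
\[ n^{d-1}\sum_jy_j\mu_\phi(S_j)^{1-1/d}\leq\frac1d\big(dn^{d-1}D+n^{d-1}\cost(\phi)\big).\qedhere \]
\end{proof}

\begin{lem}\label{l:count}
Suppose $X$ satisfies \eqref{e:snow} for some $p\geq 1$. Let $\mathscr P$ be a partition of $X$ such that each set of diameter at most $r$ meets at most $N$ of its members. Then a sequence $x_1,\dots,x_m$ meets at most
\[ N\Big(1+M\sum_{i<m}\min\{1,(\rho(x_i,x_{i+1})/r)^p\}\Big) \]
members of $\mathscr P$.
\end{lem}

\begin{proof}
Cut the sequence into consecutive runs, each as long as possible subject to $M\sum\rho(x_i,x_{i+1})^p\leq r^p$ within the run. By \eqref{e:snow}, each run has diameter at most $r$. Each run but the last, together with the step that follows it, contributes at least $1/M$ to the sum in the statement.
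\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cubes}(2)]
Constants in this proof may depend on $\lambda,p,M$ and $N$. Since $p>1$, we have $\sum_k\ell_k\min\{1,(s/\ell_k)^p\}\lesssim s$ for all $s\geq 0$. Apply Lemma \ref{l:count} to $\scrD_k$ with $r=\ell_k$, multiply by $\ell_k$ and sum over $k$. This shows that \eqref{e:paths} holds for the family $\scrD$, with weights $c\,\ell(Q)$ and $D=\ell_0$, if $c>0$ is small. By Lemma \ref{l:LW},
\begin{equation}\label{e:lower}
\sum_{Q\in\scrD}\ell(Q)\mu(A\cap Q)^{1-1/d}\lesssim\ell_0+\Lambda_d(A)
\end{equation}
for all probability measures $\mu$ and Borel sets $A$. Taking $A=X$ and using part (1), we obtain the two-sided estimate.

The integral over $A$ of the sum in \eqref{e:pointwise} is at most the left-hand side of \eqref{e:lower}. So this sum is finite almost everywhere on any closed set $A$ with $\Lambda_d(A)<\infty$. A $d$-rectifiable measure is carried by countably many such sets, and therefore satisfies \eqref{e:pointwise}. The converse is in part (1).
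\end{proof}

\section{Failure of local criteria}\label{s:nolocal}

In this section we prove Theorem \ref{t:nolocal}. Both sets are made of horizontal plates, with many thin parallel plates hovering above each one. In $E$ the thin direction is always the same, so $E$ lies in a cylinder over a rectifiable curve. In $F$ the thin direction changes from one generation to the next.

\subsection{Construction}
Write points of $\R^{d+1}$ as $(x,t)$, with $x\in\R^d$ and height $t$. Let
\[ \kappa=10C_0\sqrt{d+1},\qquad\tau_j=\Big(\frac{j}{j+1}\Big)^2\in[\tfrac14,1)\quad(j\geq 1),\qquad w_0=\tfrac12. \]
Choose powers of two $L_1,w_1,L_2,w_2,\dots$, in this order, so small that, with $m_j=2^{-j-2}L_j$,
\begin{equation}\label{e:params}
\kappa L_j\leq\frac{2^{-j}}{100d}\,w_{j-1}\qquad\text{and}\qquad 4w_j\leq\frac{m_j}{\kappa}\,\omega\Big(\frac{m_j}{\kappa}\Big).
\end{equation}

Fix directions $i(j)\in\{1,\dots,d\}$ for $j\geq 1$. The only \emph{$0$-block} is $[0,1)^{d+1}$, and the only \emph{$0$-plate} is $[0,\frac12]^d\times\{0\}$. Let $j\geq 1$ and suppose the $(j-1)$-plates have been defined. A \emph{$j$-block} is a cube of $\Delta$ of side $L_j$ whose bottom face lies in a $(j-1)$-plate, at distance at least $\kappa L_j$ from the relative boundary of that plate. The \emph{$j$-plates} of a $j$-block $R=z+[0,L_j)^{d+1}$ are the sets
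\[ z+\Big(\big\{x\in[m_j,L_j-m_j]^d:2kw_j\leq x_{i(j)}\leq(2k+\tau_j)w_j\big\}\times\{sw_j\}\Big), \]
where $s\in\{1,2\}$ and $k$ is an integer with $m_j\leq 2kw_j<L_j-m_j$.

Let $E$ be the closure of the union of all plates when $i(j)=1$ for every $j$. Let $F$ be the corresponding set when $i(j)\equiv j\pmod d$.

For $j\geq 1$, the \emph{contents} of a $j$-block $R$ is the closure of the union of the plates of generation at least $j$ in $R$. The following hold for both sets, by \eqref{e:params} and induction.
\begin{enumerate}
\item[(a)] The contents of $R=z+[0,L_j)^{d+1}$ lies in $z+([m_j,L_j-m_j]^d\times[w_j,3w_j])$. Each of its points lies on, or at most $3w_{j+1}$ vertically above, a $j$-plate of $R$.
\item[(b)] A $j$-plate has sides of length at least $w_j/4$, and its height is a multiple of $w_j$. It is at distance at least $w_j$ from every other plate of generation at most $j$.
\item[(c)] Within distance less than $\kappa L_j$ of a $j$-block $R$, $j\geq 1$, the set consists of the horizontal plane through the bottom of $R$, together with the contents of $j$-blocks standing on the same plate.
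\end{enumerate}

The plates of a $j$-block have total area $\tau_j(L_j-2m_j)^d$. The bottom faces of the $(j+1)$-blocks cover a proportion at least $1-2^{-j-1}$ of each $j$-plate. Since $\tau_1\cdots\tau_{j-1}=j^{-2}$, the number $N_j$ of $j$-blocks satisfies
\begin{equation}\label{e:Nj}
N_jL_j^d\sim j^{-2}\qquad(j\geq 1).
\end{equation}
So the plates have finite total area, and the set of points lying in infinitely many blocks is $\scrH^d$-null. Every other point of $E$ or $F$ lies on a plate. Hence both sets have finite measure.

Both sets are also lower content $d$-regular. Indeed, let $z$ lie on a $j$-plate, or lie in infinitely many blocks, in which case we put $j=\infty$. Given $0<r\leq 3$, take the largest $k\leq j$ with $r\leq 6w_k$. By (a), $z$ is within $r/2$ of a $k$-plate. By (b), this plate meets $B(z,r)$ in a set of content $\gtrsim r^d$.

\subsection{Local congruence}
To each $j$-block $R$ of $E$ we associate a $j$-block $R'$ of $F$ and an isometry $T_R$ with $T_R(R)=R'$. For the $0$-block, $T_R$ is the identity. If $R$ is a $j$-block inside the $(j-1)$-block $S$, put $R'=T_S(R)$. Let $T_R$ be the affine map taking $R$ to $R'$ whose linear part interchanges the coordinates $x_1$ and $x_{i(j)}$, where $i(j)$ is the direction used for $F$. Then $T_R$ maps the dyadic subcubes, the $j$-plates and the $(j+1)$-blocks of $R$ bijectively to those of $R'$.

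For $Q\in\Delta$, let $R$ be the smallest block of $E$ containing $Q$, and put $\sigma(Q)=T_R(Q)$. By induction on the generation, $\sigma$ is a bijection which preserves side-lengths and inclusions.

\begin{proof}[Proof of Theorem \ref{t:nolocal}(1)]
Let $R$ be as above, of generation $j$. Put $T=T_R$, $\ell=\ell(Q)$ and $E'=T^{-1}(F)$. If $j\geq 1$, let $P$ be the part of the horizontal plane through the bottom of $R$ which lies within distance $\kappa L_j/2$ of $R$. If $j=0$, let $P=\emptyset$. Let $G$ be the union of $P$ and the $j$-plates of $R$. Then $G\subseteq E\cap E'$.

If $Q$ meets a $(j+1)$-block, then it contains that block, and so it meets $G$. The points of $E\cup E'$ in $R\setminus G$ all lie in $(j+1)$-blocks. Hence $Q$ meets $E$ if and only if it meets $G$, and the same is true of $E'$. This proves the first assertion.

Suppose now that $Q$ meets $E$. The ball $B=C_0B_Q$ has radius $\kappa\ell/10\geq\ell$. Since $T$ only translates and permutes horizontal coordinates, (a) and (c) also describe $E'$ near $R$. There are three cases.

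\emph{Case 1: $j\geq 1$ and $\ell\geq m_j/\kappa$.} By (a) and (c), each point of $(E\cup E')\cap B$ is within $3w_j$ of $P$. By \eqref{e:params}, $d_B(E,E')\leq 3w_j/\ell\leq\omega(\ell)$.

Outside Case 1, $B$ misses the contents of every other $j$-block, since by (a) these are at distance at least $m_j$ from $R$. So each point of $(E\cup E')\cap B$ lies in $G$ or in the contents of a $(j+1)$-block of $R$.

\emph{Case 2: Case 1 does not apply, and $\ell\geq m_{j+1}/\kappa$.} Each such point is within $3w_{j+1}$ of $G$. So $d_B(E,E')\leq 3w_{j+1}/\ell\leq\omega(\ell)$.

\emph{Case 3: $\ell<m_{j+1}/\kappa$.} Now $Q$ is disjoint from all $(j+1)$-blocks. As it meets $G$, its bottom face is level with $P$ or with a $j$-plate. Let $S$ be a $(j+1)$-block of $R$. If the bottoms of $Q$ and $S$ are level, their projections to $\R^d$ are disjoint. If not, the two levels differ by at least $w_j$. In either case, (a) shows that $Q$ is at distance at least $m_{j+1}$ from the contents of $S$. Thus $E\cap B=G\cap B=E'\cap B$, and $d_B(E,E')=0$.
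\end{proof}

\subsection{Covering the first set}

\begin{proof}[Proof of Theorem \ref{t:nolocal}(2)]
Let $\Sigma_j$ be the image of the union of the $j$-plates of $E$ under $(x,t)\mapsto(x_1,t)$. A $j$-block projects to a dyadic square of side $L_j$ whose bottom edge lies in $\Sigma_{j-1}$. There are at most $\scrH^1(\Sigma_{j-1})/L_j$ such squares. Blocks over the same square have plates with the same projections, namely at most $L_j/w_j$ segments of length $\tau_jw_j$. Hence
\[ \scrH^1(\Sigma_j)\leq\tau_j\scrH^1(\Sigma_{j-1})\leq(j+1)^{-2}. \]
Join each of these segments to $\Sigma_{j-1}$ by a vertical segment of length at most $2w_j\leq 8\tau_jw_j$. We see that $\Sigma_0\cup\dots\cup\Sigma_j$ lies in a connected finite union of segments, of length bounded independently of $j$. By the Arzel\`a--Ascoli theorem, the projection of $E$ lies in the image of a Lipschitz curve $\gamma=(\gamma_1,\gamma_2)\colon[0,1]\to\R^2$. The image of
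\[ (s,x_2,\dots,x_d)\mapsto(\gamma_1(s),x_2,\dots,x_d,\gamma_2(s)) \]
on $[0,1]^d$ then contains $E$.
\end{proof}

\subsection{The second set is not covered}

\begin{proof}[Proof of Theorem \ref{t:nolocal}(3)]
Let $F_\infty$ be the set of points lying in infinitely many blocks of $F$. All $j$-blocks contain the same number of $(j+1)$-blocks. So $F_\infty$ carries a probability measure $\mu$ which gives mass $1/N_j$ to each $j$-block. We show that $\mu$ is purely $d$-unrectifiable.

By (a) and (b), each $z=(x,t)\in F_\infty$ satisfies
\begin{equation}\label{e:gaps}
x_{i(k)}\in 2w_k\Z+[0,w_k]\quad\text{and}\quad t\in w_k\Z+[0,w_k/2]\qquad\text{for all } k\geq 1.
\end{equation}
For $j\geq 1$, define $\pi_j(z)$ by rounding $t$ down to $w_j\Z$, and rounding $x_{i(k)}$ down to $2w_k\Z$ for $k=j,\dots,j+d-1$. These $d$ values of $k$ account for every horizontal coordinate; this is where we use the rotation of the directions. The point $\pi_j(z)$ lies in the same $j$-block as $z$. Because of the gaps in \eqref{e:gaps},
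\[ |\pi_j(z)-\pi_j(z')|\leq 2|z-z'|,\qquad\text{and}\qquad\pi_j(z)=\pi_j(z')\ \text{ if }\ |z-z'|<L_{j+d}. \]
It follows that
\begin{equation}\label{e:sumround}
\sum_{j\geq 1}\min\{L_j,|\pi_j(z)-\pi_j(z')|\}\leq(2+2d)|z-z'|.
\end{equation}
Indeed, the terms with $L_j\leq|z-z'|$ add up to at most $2|z-z'|$, and at most $d$ other terms are non-zero.

Let $z_1,\dots,z_m\in F_\infty$. Apply Lemma \ref{l:count}, with $p=M=1$, to the sequence $\pi_j(z_1),\dots,\pi_j(z_m)$ and the dyadic cubes of side $L_j$. Multiplying by $L_j$, summing over $j$ and using \eqref{e:sumround}, we get
\[ \sum_{j\geq 1}L_j\,\#\{j\text{-blocks containing some }z_i\}\lesssim 1+\sum_{i<m}|z_i-z_{i+1}|. \]
So Lemma \ref{l:LW} applies in $F_\infty$, with weight $cL_j$ on each $j$-block. For a Borel set $A\subseteq F_\infty$ and a $j$-block $R$ we have $\mu(A\cap R)\leq 1/N_j$. Together with \eqref{e:Nj}, this gives
\[ 1+\Lambda_d(A)\gtrsim\sum_{j\geq 1}L_j\sum_{j\text{-blocks }R}\mu(A\cap R)^{1-1/d}\geq\mu(A)\sum_{j\geq 1}L_jN_j^{1/d}\gtrsim\mu(A)\sum_{j\geq 1}j^{-2/d}. \]
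The last series diverges because $d\geq 2$. Hence $\mu(A)=0$ whenever $\Lambda_d(A)<\infty$. By Lemma \ref{l:basic}(2), $\mu$ vanishes on every Lipschitz image, and so countably many of these cannot cover $F$.
\end{proof}

\end{document}
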